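\documentclass[a4paper,UKenglish,cleveref,autoref,thm-restate]{lipics-v2021}
\title{A Power Lower Bound for Digit Changes of Arguments of Algebraic Numbers}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{Digit Changes of Arguments of Algebraic Numbers}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc[500]{Mathematics of computing~Discrete mathematics}
\keywords{Digit Expansions, Logarithms of Algebraic Numbers, Linear Recurrences,
Diophantine Approximation, Transcendence}
\hideLIPIcs
\nolinenumbers

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\GG}{\mathbb G}
\newcommand{\ba}{\boldsymbol a}
\newcommand{\bn}{\boldsymbol n}
\newcommand{\bw}{\boldsymbol m}
\newcommand{\bp}{\boldsymbol p}
\newcommand{\bu}{\boldsymbol u}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\one}{\boldsymbol 1}
\DeclareMathOperator{\ord}{ord}
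\DeclareMathOperator{\Rec}{Rec}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\maketitle

\begin{abstract}
The argument of a complex algebraic number, measured as a fraction of a full turn, is
either rational or transcendental. In the second case it is expected to be normal in
every base, yet irrationality measures guarantee only about $\log N$ non-zero digits
among the first $N$. We prove a power lower bound: the first $N$ digits contain more
than $N^c$ digit changes, for an explicit $c>0$. The same holds for real logarithms of
algebraic numbers divided by $\pi$. For $\arctan(1/2)/\pi$, $\arccos(1/3)/\pi$, and
$(\log 2)/\pi$ one can take $c=1/200$. The bound follows from an effective theorem that
limits the combined quality of many approximations whose denominators are powers of
the base, even when none of them is unusually good.
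\end{abstract}

\section{Introduction}
\subsection{Main Results}
Fix an integer $b\geq 2$ and expand an irrational real number as
$\theta=\lfloor\theta\rfloor+\sum_{n\geq1}d_nb^{-n}$, with $d_n\in\{0,\ldots,b-1\}$.
For an integer $\ell\geq1$ put
\[
 D_\ell(\theta,N):=\#\{1\leq n\leq N : d_n\neq d_{n+\ell}\}\, .
\]
Thus $D_1$ counts \emph{digit changes}, and $D_\ell$ counts failures of the period
$\ell$. If $\theta$ is normal in base $b$ then these quantities grow linearly in $N$.
A lower bound for $D_1$ gives a bound of the same order for the number of non-zero
digits and, in base~2, for the number of occurrences of each digit.

The classical irrational constants are expected to be normal~\cite{Ada10}, but even
weak consequences of normality are hard to prove. Bailey, Borwein, Crandall, and
Pomerance~\cite{BBCP} showed that an irrational algebraic number of degree $d$ has
$\gg N^{1/d}$ ones among its first $N$ binary digits. Their argument substitutes the
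expansion into the minimal polynomial, so it says nothing about transcendental numbers.
For logarithms of algebraic numbers and their quotients, the standard bound comes from
an irrationality measure and has order $\log N$~\cite{Riv08}. To our knowledge, no power
bound for any of these numbers appears in the literature.

We solve this problem for all real quotients of a logarithm by $\pi i$ or by $\pi$.
Let $\theta$ be real and suppose that $\alpha=e^{2\pi i\theta}$ or
$\alpha=e^{2\pi\theta}$ is algebraic and not a root of unity. Let $r$ be the rank of
the multiplicative group generated by the conjugates of $\alpha$. Our main result,
Theorem~\ref{thm:digits}, says that for every base $b$, every $\ell$, and all
sufficiently large $N$,
\[
 D_\ell(\theta,N)>N^{1/(200r^2)}\, .
\]
We draw two consequences. The first is dynamical: an infinite orbit of a rational point
of $(0,1)$ under the logistic map $x\mapsto4x(1-x)$ crosses the midpoint more than
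$N^{1/200}$ times in its first $N$ steps. The second is a transcendence criterion:
$\cos\pi\theta$ and $e^{\pi\theta}$ are transcendental whenever $\theta$ is irrational
and $D_1(\theta,N)=N^{o(1)}$.

\subsection{Technical Contributions}
A run of equal digits between positions $n$ and $m$ gives an approximation to
$(b-1)\theta$ with denominator $b^n$ and error $O(b^{-m})$. An irrationality measure
bounds each ratio $m/n$ separately. This cannot give a power bound, as the next example
shows.

\begin{example}
\label{ex:plouffe}
Let $x_0:=1/2$ and $x_{n+1}:=2x_n/(1-x_n^2)$. The sequence starts
$\frac12,\frac43,-\frac{24}7,\frac{336}{527},\ldots$. We have $x_n=\tan(2^n\pi\theta)$,
where $\theta=\arctan(1/2)/\pi$ is Plouffe's constant. Hence $x_n<0$ exactly when the
binary digit $d_{n+1}$ of $\theta$ is~1; see~\cite{BG95}. Here
$e^{2\pi i\theta}=(3+4i)/5$ and $r=1$.

Suppose that the sign of $x_n$ eventually changed only at the indices $j^{300}$. The
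ratios of consecutive indices tend to~1, so no truncation of $\theta$ would violate an
inequality of Roth or Ridout type. Theorem~\ref{thm:digits} excludes this behaviour,
since it would leave only about $N^{1/300}$ sign changes up to time $N$.
\end{example}

We bound the product of the ratios instead. Over all the runs up to position $N$ this
product telescopes to a constant multiple of $N$. Theorem~\ref{thm:main} shows that the
product over any $N^c$ runs is at most $N^{1-c}$.

The proof uses auxiliary polynomials with one variable for each run. Since there can be
$N^c$ variables, the volume and dimension estimates may lose only factors that are
polynomial in the number of variables. Nor can we assume that the denominators increase
rapidly. We meet these constraints in two ways. First, we prove an interpolation lemma
with polynomial loss and no separation hypothesis, by adding a curve to itself until it
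fills a coset of an algebraic subgroup. Second, we avoid proving that any particular
auxiliary polynomial is non-zero at a point. The arithmetic is used to show that two
filtrations on a space of linear recurrence sequences agree up to small codimension.
The interpolation lemma then supplies a partition of unity that is incompatible with
this agreement. No bound on the height of the partition of unity is needed.

\subsection{Related Work}
For algebraic irrationals, Bugeaud and Evertse~\cite{BE08} deduced from the quantitative
Subspace Theorem that there are at least $(\log N)^{3/2-o(1)}$ digit changes. The
related problem of counting distinct blocks of digits is treated
in~\cite{AB07,BE08,Ste26}, and for $e$ and some other transcendental numbers
in~\cite{Ada10}.

Baker's theorem~\cite{Bak75} shows that the numbers considered here have finite
irrationality exponent, which gives $D_1(\theta,N)\gg\log N$. The recent proof that
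$\pi$ has irrationality exponent~2~\cite{OAI26} has led to much better, though
ineffective, exponents for logarithms and their quotients~\cite{Chu26,CC26}. The
exponents in~\cite{CC26} depend on the rank of a group generated by conjugates, as ours
does. A better irrationality exponent improves only the constant in front of $\log N$.
Yu~\cite{Yu26a,Yu26b} has proved an analogue of Ridout's theorem for $\pi$, from which
it follows that $D_1(\pi,N)/\log N\to\infty$.

Several of our tools are established ones. Evaluating polynomials in $z$ and
$e^{2\pi iz}$ at the points of $\ZZ+\ZZ\theta$ is Schneider's method~\cite{Sch34}. The
Gaussian factor in Section~\ref{sec:sampling} is a standard device of sampling
theory~\cite{SS07}. Our filtration by gain is a slope filtration in the sense of
Faltings and W\"ustholz~\cite{FW94}, and bases adapted to two filtrations are used as
in Corvaja and Zannier~\cite{CZ04}. For the passage from an inequality on curves to an
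interpolation theorem on an algebraic group, see Fischler and Nakamaye~\cite{FN14}. A
weighted version, with one variable for each approximation and widely separated
weights, is central to~\cite{OAI26}.

\section{Counting Digit Changes}
\label{sec:digits}
This section derives the digit bound and its corollaries from Theorem~\ref{thm:main}.
That theorem is proved in Sections~\ref{sec:rec} and~\ref{sec:product}.

\subsection{Logarithms of Algebraic Numbers}
Let $\alpha$ be a non-zero algebraic number that is not a root of unity. Write
$r(\alpha)$ for the rank of the subgroup of $\CC^\times$ generated by the conjugates of
$\alpha$ over $\QQ$, and put
\[
 c(\alpha):=\frac1{200\,r(\alpha)^2}\, .
\]
We have $1\leq r(\alpha)\leq\deg\alpha$, and $r(\alpha)$ is unchanged if $\alpha$ is
replaced by a positive power. The rank is~1 if $\alpha$ is rational, or quadratic of
modulus~1.

We need one consequence of Baker's theorem~\cite[Theorem 3.1]{Bak75}. If $\theta\in\CC$
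satisfies $e^{2\pi i\theta}=\alpha$, then there is an effectively computable $C>0$ such
that
\begin{equation}
 |\gamma+s\theta|\geq\max(2,|\gamma|,|s|)^{-C}
 \qquad\bigl((\gamma,s)\in\ZZ^2\setminus\{(0,0)\}\bigr)\, .
\label{eq:baker}
\end{equation}

\subsection{The Lower Bound}
\begin{theorem}
\label{thm:digits}
Let $\theta$ be a real number such that $\alpha=e^{2\pi i\theta}$ or
$\alpha=e^{2\pi\theta}$ is algebraic and not a root of unity. For all $b\geq2$ and
$\ell\geq1$ we have $D_\ell(\theta,N)>N^{c(\alpha)}$ whenever $N$ exceeds an
effectively computable bound.
\end{theorem}
\begin{proof}
The number $\theta$ is irrational; in the second case this follows from the
transcendence of $e^\pi$. So the positions $\nu_1<\nu_2<\cdots$ at which
$d_n\neq d_{n+\ell}$ form an infinite sequence. Put $\theta':=(b^\ell-1)\theta$. Then
\[
 \theta'\in\ZZ+\sum_{j\geq1}(d_{\nu_j+\ell}-d_{\nu_j})\,b^{-\nu_j}\, .
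\]
Truncating after the $j$-th term gives $p_j\in b^{-\nu_j}\ZZ$ with
$|\theta'-p_j|\leq b\cdot b^{-\nu_{j+1}}$.

Let $t$ be the number of $j$ with $\nu_j<N$, so that $t\leq D_\ell(\theta,N)$. For
$j\leq t$ put $n_j:=\nu_j$ and $m_j:=\min(\nu_{j+1},N)$. Then $\prod_jm_j/n_j=N/\nu_1$,
which exceeds $N^{1-c(\alpha)}$ for large $N$. Apply Theorem~\ref{thm:main} with
$\kappa=b$, to $\theta'$ and the $p_j$ in the first case, and to $-i\theta'$ and the
$-ip_j$ in the second. It gives $t>N^{c(\alpha)}$.
\end{proof}

\begin{corollary}
Let $x_0\in(0,1)$ be algebraic, with infinite orbit under $x_{n+1}=4x_n(1-x_n)$. There
is $c>0$ such that, for all large $N$, the points $x_{n-1}$ and $x_n$ lie on opposite
sides of $1/2$ for more than $N^c$ values of $n\leq N$. If $x_0$ is rational then one
can take $c=1/200$.
\end{corollary}
\begin{proof}
Write $x_0=\sin^2\pi\theta$, so that $x_n=\sin^2(2^n\pi\theta)$ and $\theta$ is
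irrational. The number $\alpha=e^{2\pi i\theta}$ satisfies
$\alpha+\alpha^{-1}=2-4x_0$. In base~2 we have $x_{n-1}>1/2$ if and only if
$d_n\neq d_{n+1}$. Hence $x_{n-1}$ and $x_n$ lie on opposite sides of $1/2$ if and only
if $d_n\neq d_{n+2}$. Take $\ell=2$ in Theorem~\ref{thm:digits}.
\end{proof}

\begin{corollary}
Let $\theta$ be an irrational real number such that, in some base,
$\liminf_{N\to\infty}\log D_1(\theta,N)/\log N=0$. Then $\cos\pi\theta$ and
$e^{\pi\theta}$ are transcendental.
\end{corollary}
\begin{proof}
Otherwise $e^{2\pi i\theta}$ or $e^{2\pi\theta}$ is algebraic, and neither is a root of
unity.
\end{proof}
For example, the corollary applies to
$\theta=\sum_{j\geq3}2^{-\lfloor j^{\log j}\rfloor}$.

\subsection{Overview of Theorem~\ref{thm:main} and its Proof}
\begin{restatable}{theorem}{mainthm}
\label{thm:main}
Let $\theta\in\CC$ be such that $\alpha=e^{2\pi i\theta}$ is algebraic and not a root
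of unity, and put $c:=c(\alpha)$. Let $b\geq2$ be an integer and let $\kappa\geq1$.
There is an effectively computable $N_0$ with the following property. Let $N\geq N_0$,
$t\leq N^c$, and
\[
 1\leq n_1<m_1\leq n_2<m_2\leq\cdots\leq n_t<m_t\leq N
\]
be integers. If for each $j$ there is $p_j\in b^{-n_j}\ZZ[i]$ with
$|\theta-p_j|\leq\kappa b^{-m_j}$, then $\prod_{j=1}^tm_j/n_j\leq N^{1-c}$.
\end{restatable}

Suppose that the product is larger. We work with polynomials in $X_1,\ldots,X_t$. The
\emph{degree} of a polynomial is computed with weights $n_j$, and its \emph{order} of
vanishing at a long progression of integer points on the diagonal is computed with
weights $m_j$. Degree controls denominators and order controls size. Let $F^G$ be the
span of the polynomials whose order exceeds their degree by at least $G$.

Now consider sequences $(f_s)$ of polynomials that satisfy a fixed linear recurrence of
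order $M$, whose characteristic roots are products of powers of conjugates of $\alpha$.
Such a sequence is determined by its terms on either of the blocks $[0,M)$ and
$[M,2M)$. Requiring that $f_s(X_1+sp_1,\ldots,X_t+sp_t)\in F^G$ on the first block, or
on the second, defines two filtrations $\mathcal F_0^G$ and $\mathcal F_1^G$.

The first step is analytic. The terms on both blocks are obtained by sampling the same
entire functions of exponential type, and one block already samples them at the
critical rate. So, after a small proportion of extra linear conditions, a sequence that
is small on one block is small on the other.

The second step is arithmetic. Translation by $(p_1,\ldots,p_t)$ respects the
denominators, so the relevant small numbers are zero. We conclude that
$\mathcal F_0^G$ and $\mathcal F_1^G$ agree, up to a small shift in $G$ and a small
codimension.

The third step uses the size of the product. It provides a sequence $\Phi$ such that
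multiplication by $\Phi$ raises the first filtration and multiplication by $1-\Phi$
raises the second. Since $f=\Phi f+(1-\Phi)f$, the identity map raises the filtration
on a subspace of small codimension. Iterating, we find that $F^G$ is larger than a
dimension count allows.

\section{Recurrence Sequences of Polynomials}
\label{sec:rec}
In the rest of the paper we fix data as in Theorem~\ref{thm:main} and assume that
$\prod_jm_j/n_j>N^{1-c}$. We take $N$ to be sufficiently large. The constants implied
by $O(\cdot)$ and $\ll$ are effectively computable and depend only on $\theta$, $b$,
and $\kappa$. In particular, they do not depend on $t$.

\subsection{Choice of Parameters}
\label{sec:param}
Let $\Gamma$ be the group generated by the conjugates of $\alpha$ and let $r$ be its
rank. After multiplying $\theta$, $\kappa$, and the $p_j$ by the order of the torsion
subgroup, we may assume that $\Gamma$ is free, with basis $\beta_1,\ldots,\beta_r$. Put
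\[
 \tau:=\lfloor N^c\rfloor,\qquad Q:=\tau^r,\qquad\rho:=1+1/\tau\, .
\]
Then $t\leq\tau\leq Q$, $N\geq Q^{200r}$, and $\log N\ll\log Q$. The product of the
ratios $m_j/n_j$ is at least $N/(2Q)$.

Discard the indices with $m_j\leq Q^{21}$, and increase $n_j$ to $Q^{21}$ if
$n_j<Q^{21}<m_j$. This divides the product by at most $Q^{21}$. Next discard the
indices with $m_j<\rho n_j$, which divides it by at most $\rho^\tau<3$. After
renumbering we have $1\leq t\leq\tau$ and
\begin{equation}
 n_1\geq Q^{21},\qquad m_j\geq\rho n_j,\qquad
 \frac N{6Q^{22}}\leq k:=\prod_{j=1}^t\frac{m_j}{n_j}\leq\frac N{Q^{21}}\, .
\label{eq:normal}
\end{equation}
Write $\bn=(n_j)$, $\bw=(m_j)$, $\bp=(p_j)$, and $\one=(1,\ldots,1)\in\CC^t$. Define
\[
 L:=\lfloor k/Q^7\rfloor,\qquad U:=Q^{65},\qquad
 A:=\lfloor N/Q^{16}\rfloor,\qquad h:=N/Q^{15}\, .
\]
Then $N/(7Q^{29})\leq L\leq A$. Factors of size $e^{O(h)}$ will be error terms. They
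include $N^{O(A)}$ and $N^{O(t)}$, and they are less than $b^N$ because $h=o(N)$.

\subsection{Two Recurrences}
For $\bu\in\ZZ^r$ write $\beta^{\bu}:=\beta_1^{u_1}\cdots\beta_r^{u_r}$. The absolute
Galois group of $\QQ$ acts on $\Gamma\cong\ZZ^r$ through a finite group of integer
matrices. Let $\|\bu\|$ be the maximum of $|\sigma\bu|_\infty$ over these matrices
$\sigma$. This is an invariant norm, and $|\bu|_\infty\leq\|\bu\|\leq C_0|\bu|_\infty$
for a fixed integer $C_0$. Put
\[
 \mathcal U_1:=\{\beta^{\bu}:\|\bu\|\leq U\},\qquad
 \mathcal U_2:=\{\beta^{\bu}:\|\bu\|\leq2U\},\qquad M:=\#\mathcal U_2\, .
\]
Both sets are Galois-stable, and $\mathcal U_1\mathcal U_1\subseteq\mathcal U_2$. We
have $U^r\ll\#\mathcal U_1\leq M\ll U^r$, and so
\begin{equation}
 MU\ll Q^{130r}\leq N/Q^{70}\leq h\, .
\label{eq:MU}
\end{equation}

For a complex vector space $W$ and $j\in\{1,2\}$, let $\Rec_j(W)$ be the space of
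sequences
\[
 f_s=\sum_{\beta\in\mathcal U_j}\beta^sf^{(\beta)}\qquad(s\in\ZZ)\, ,
\]
with \emph{components} $f^{(\beta)}\in W$. These are the solutions of the linear
recurrence with set of characteristic roots $\mathcal U_j$. Any $\#\mathcal U_j$
consecutive terms can be prescribed freely, and they determine the sequence. We use the
two blocks
\[
 S_0:=\{0,\ldots,M-1\},\qquad S_1:=\{M,\ldots,2M-1\}\, .
\]
Unless stated otherwise, $\gamma$ ranges over $\{0,\ldots,L-1\}$ and $s$ over
$S_0\cup S_1$.

\begin{proposition}
\label{prop:rec}
There is a positive integer $\delta\leq e^{O(h)}$ such that the following hold for all
$\iota\in\{0,1\}$ and $f\in\Rec_2(W)$.
\begin{enumerate}
\item Each component of $f$ is a linear combination of the terms $f_{s'}$,
$s'\in S_\iota$, with coefficients of modulus at most $e^{O(h)}$.
\item For each $s\in S_0\cup S_1$, the vector $\delta f_s$ is a $\ZZ$-linear
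combination of the terms $f_{s'}$, $s'\in S_\iota$.
\end{enumerate}
\end{proposition}
\begin{proof}
The elements of $\mathcal U_2$ lie in a fixed number field and have logarithmic height
$O(U)$. By Liouville's inequality, $|\beta|$ and $|\beta-\beta'|$ lie between
$e^{-O(U)}$ and $e^{O(U)}$ for distinct $\beta,\beta'\in\mathcal U_2$. Lagrange's
formula shows that the inverse of the matrix
$(\beta^s)_{s\in S_\iota,\beta\in\mathcal U_2}$ has entries of modulus at most
$e^{O(MU)}$. With~\eqref{eq:MU}, this proves Item~1.

Choose a positive integer $q\leq e^{O(U)}$ such that $q\beta$ is an algebraic integer
for all $\beta\in\mathcal U_2$. By Galois stability, $\prod_\beta(Z-q\beta)$ is a monic
polynomial over $\ZZ$. Since $\mathcal U_2$ is closed under inversion, both
$(q^sf_s)_s$ and $(q^sf_{2M-1-s})_s$ satisfy the recurrence with this characteristic
polynomial. Item~2 follows with $\delta:=q^{2M}$.
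\end{proof}

\subsection{Sampling}
\label{sec:sampling}
Let $\mathcal V:=\Rec_2(\CC[z]_{\leq A})$, where the subscript bounds the degree. For
$P\in\mathcal V$, let $\|P\|$ be the Euclidean norm of the vector of all coefficients
of all components of $P$. Put
\[
 \ev_\iota(P):=\max_{s\in S_\iota}\max_\gamma|P_s(\gamma+s\theta)|,\qquad
 \ev(P):=\max(\ev_0(P),\ev_1(P))\, .
\]
Since $|\gamma+s\theta|\leq N$ and $|\beta^s|\leq e^{O(MU)}$, we have the trivial bound
\begin{equation}
 \ev(P)\leq e^{O(h)}\|P\|\, .
\label{eq:trivial}
\end{equation}
The next proposition is where the equation $e^{2\pi i\theta}=\alpha$ ties the
recurrence to $\theta$.

\begin{proposition}
\label{prop:sample}
There is a subspace $\mathcal V^\circ\subseteq\mathcal V$ of codimension
$O(ML/Q^{15})$ such that, for all $P\in\mathcal V$ and $\iota\in\{0,1\}$,
\[
 \ev(P)\leq e^{O(h)}\Bigl(\ev_\iota(P)+\dist(P,\mathcal V^\circ)
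 +e^{-Q^5N}\|P\|\Bigr)\, .
\]
\end{proposition}
\begin{proof}
Let $\mathcal V':=\Rec_2(\CC[z]_{<L})$, a subspace of dimension $ML$. For
$P\in\mathcal V'$ and $s\in S_\iota$, Lagrange interpolation at the $L$ points
$\gamma+s\theta$ bounds the coefficients of $P_s$ by $L(2N)^L\ev_\iota(P)$. By
Proposition~\ref{prop:rec}(1),
\begin{equation}
 \|P\|\leq e^{O(h)}\ev_\iota(P)\qquad(P\in\mathcal V')\, .
\label{eq:large}
\end{equation}

We next find a subspace of codimension little more than $ML$ on which $\ev$ is very
small. Put $u_0:=U/Q^{15}$ and $d:=\lfloor L/Q^{15}\rfloor$. Then $d\geq N/Q^{45}$, so
$u_0d\geq Q^5N$ and $M=o(d)$. Partition $\mathcal U_2$ into maximal geometric
progressions of ratio $\alpha$. Each has length $O(U)$. There are $O(U^{r-1})$ of them,
since the exponent of the last term of each lies within bounded distance of the sphere
$\|\bu\|=2U$. To $P\in\mathcal V$ and a progression
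$\beta,\beta\alpha,\ldots,\beta\alpha^{u-1}$ we associate the entire function
\[
 \varphi(z):=\sum_{l=0}^{u-1}P^{(\beta\alpha^l)}(z)\,e^{2\pi ilz}\, .
\]
As $e^{2\pi i(\gamma+s\theta)}=\alpha^s$, the value $P_s(\gamma+s\theta)$ is the sum of
the numbers $\beta^s\varphi(\gamma+s\theta)$ over all progressions. Let $\mathcal V''$
consist of those $P$ such that, for every progression, $\varphi$ vanishes on
$\frac1v\ZZ\cap[-d,L+d)$, where $v:=u+u_0$. The codimension of $\mathcal V''$ is at
most
\begin{equation}
 \bigl(M+O(U^{r-1}u_0)\bigr)(L+2d)=ML\bigl(1+O(Q^{-15})\bigr)\, .
\label{eq:codim}
\end{equation}

Let $P\in\mathcal V''$, and fix $\gamma$ and a progression. Write $z=\gamma+x+iy$ and
$d':=d+1/(2v)$. The function
\[
 \psi(z):=\frac{\varphi(z)\,e^{-\pi iuz}}{\sin\pi vz}\,
 \exp\bigl(-u_0(z-\gamma)^2/d'\bigr)
\]
is holomorphic on the square $|x|,|y|\leq d'$. On the boundary of this square we have
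$|\varphi(z)e^{-\pi iuz}|\leq e^{O(h)}\|P\|e^{\pi u|y|}$ and
$|\sin\pi vz|\geq\frac14e^{\pi v|y|}$. Hence, on the boundary,
\[
 |\psi(z)|\leq e^{O(h)}\|P\|\exp\bigl(-\pi u_0|y|+u_0(y^2-x^2)/d'\bigr)
 \leq e^{O(h)}\|P\|e^{-u_0d}\, .
\]
By the maximum principle the last bound also holds at $z=\gamma+s\theta$, which is
within distance $O(M)$ of the centre. At that point
$|\varphi(z)|\leq e^{O(MU)}|\psi(z)|$. Summing over the progressions, and writing
$\varepsilon:=e^{-Q^5N}$, we get
\begin{equation}
 \ev(P)\leq e^{O(h)}\varepsilon\|P\|\qquad(P\in\mathcal V'')\, .
\label{eq:small}
\end{equation}

Put $\mathcal V^\circ:=\mathcal V'+\mathcal V''$. Let $K=e^{O(h)}$, with $K\geq1$,
bound the factors in~\eqref{eq:trivial}, \eqref{eq:large}, and~\eqref{eq:small}. Then
$K^2\varepsilon<1/2$. If $P=P'+P''$ with $P'\in\mathcal V'$ and $P''\in\mathcal V''$,
we have $\|P'\|\leq K\ev_\iota(P)+K^2\varepsilon(\|P\|+\|P'\|)$, and therefore
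\[
 \|P'\|\leq2K\ev_\iota(P)+2K^2\varepsilon\|P\|\, .
\]
Taking $P=0$ shows that the sum is direct, so~\eqref{eq:codim} gives the stated
codimension. Since $\ev(P)\leq K\|P'\|+K\varepsilon(\|P\|+\|P'\|)$, the stated
inequality holds on $\mathcal V^\circ$. For general $P$, apply this case to the
orthogonal projection of $P$ onto $\mathcal V^\circ$, and apply~\eqref{eq:trivial} to
the remainder.
\end{proof}

\section{The Product Bound}
\label{sec:product}
\subsection{Degree, Order, and Gain}
\label{sec:gain}
For $f\in\CC[X_1,\ldots,X_t]$ and $\ba\in\ZZ_{\geq0}^t$, write
$f^{[\ba]}:=\partial^{\ba}f/\ba!$. For $f\neq0$ define the integers
\begin{align*}
 \deg f&:=\max\{\ba\cdot\bn:X^{\ba}\text{ occurs in }f\}\, ,\\
 \ord f&:=\min\{\ba\cdot\bw:f^{[\ba]}(\gamma\one)\neq0\text{ for some }0\leq\gamma<L\}\, ,
\end{align*}
and put $\deg0:=-\infty$ and $\ord0:=\infty$. The \emph{gain} of $f$ is
$\ord f-\deg f$. Degree is invariant under translation, and the gain of a product is at
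least the sum of the gains. Let $V_x:=\{f:\deg f\leq x\}$ and let $J(x)$ be the number
of $\ba$ with $\ba\cdot\bw\leq x$. Put
\begin{gather*}
 T:=\tau^3N,\qquad\omega:=\tau^4N,\qquad V:=V_{\omega+T},\qquad
 R:=\frac{\omega^t}{t!\,n_1\cdots n_t}\, ,\\
 G^*:=\Bigl\lceil\frac\omega t\log(12Q^7)\Bigr\rceil,\qquad
 \omega':=\omega+G^*+3T\, .
\end{gather*}
Then $\omega'\ll\omega\log Q$. By~\eqref{eq:normal}, the elements of $V$ have ordinary
total degree at most $A$. In particular $\dim V\leq N^t=e^{O(h)}$.

Comparison of lattice points with volumes shows that, for $x\geq0$,
\[
 \frac{x^t}{t!\,n_1\cdots n_t}\leq\dim V_x\leq\frac{(x+tN)^t}{t!\,n_1\cdots n_t}
 \leq R\exp\Bigl(1+\frac{t(x-\omega)}\omega\Bigr)\, .
\]
The same bounds hold for $kJ(x)$ in place of $\dim V_x$. It follows that
\begin{equation}
 R\leq\dim V\ll R,\qquad LJ(\omega')\ll R,\qquad LJ(\omega)\geq\frac R{2Q^7},\qquad
 \dim V_{\omega-G^*}\leq\frac R{4Q^7}\, .
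\label{eq:counts}
\end{equation}

For $G\in\ZZ$, let $F^G$ be the span of the elements of $V$ with gain at least $G$. Any
two filtrations of a finite-dimensional space have a common \emph{adapted basis}, that
is, a basis such that each member of either filtration is spanned by the basis elements
it contains. Fix a basis of $V$ adapted to degree and order. The basis elements that
occur in the expansion of $f$ have degree at most $\deg f$ and order at least $\ord f$.
Consequently
\begin{equation}
 F^G\cap V_x\text{ is spanned by the basis elements of gain}\geq G
 \text{ and degree}\leq x\, .
\label{eq:adapted}
\end{equation}

For a sequence $f=(f_s)$ of polynomials, write $\tilde f_s(X):=f_s(X+s\bp)$. We can now
state the geometric input, which is proved in Appendix~\ref{sec:interp}.

\begin{lemma}
\label{lem:interp}
Put $G_0:=(\tau^2-2\tau)N$.
\begin{enumerate}
\item The subspace $\{f\in V_\omega:\ord f>\omega\}$ has codimension $LJ(\omega)$ in
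$V_\omega$.
\item There is $\Phi\in\Rec_1(V_T)$ such that $\ord\tilde\Phi_s\geq T+G_0$ for
$s\in S_0$, and $\ord(1-\tilde\Phi_s)\geq T+G_0$ for $s\in S_1$.
\end{enumerate}
\end{lemma}

We also need a version of the Thue--Siegel box principle that produces many independent
solutions.

\begin{lemma}
\label{lem:box}
Consider $m$ real linear forms in $n$ variables, each with coefficient vector of
$\ell^1$-norm at most $H$, where $H\geq1$. Let $B\geq2$ be an integer.
\begin{enumerate}
\item The vectors $\bx\in\ZZ^n$ with $|\bx|_\infty<B$ at which every form has modulus
less than~1 span a subspace of codimension at most $m+m\log H/\log B$.
\item If the forms have integer coefficients, then these vectors span a subspace of
codimension at most $m\log H/\log B$ in the common kernel of the forms.
\end{enumerate}
\end{lemma}
\begin{proof}
The values of each form on the grid $\{0,\ldots,B-1\}^n$ are covered by at most $HB$
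half-open unit intervals. So there are at least $B^n/(HB)^m$ grid points whose
differences all satisfy the requirements. An affine subspace of dimension $q$ contains
at most $B^q$ grid points, which gives Item~1. For Item~2, apply Item~1 to a maximal
linearly independent subfamily of the forms.
\end{proof}

\subsection{Comparing Two Filtrations}
For $\iota\in\{0,1\}$ and $G\in\ZZ$ define
\[
 \mathcal F_\iota^G:=\{f\in\Rec_2(V):\tilde f_s\in F^G\text{ for all }s\in S_\iota\}\, .
\]

\begin{proposition}
\label{prop:compare}
Let $\iota\in\{0,1\}$ and let $G$ be an integer with $-2\omega\leq G\leq G^*+T$. Then
$\mathcal F_\iota^{G+10N}\cap\mathcal F_{1-\iota}^G$ has codimension at most
$MR/Q^{10}$ in $\mathcal F_\iota^{G+10N}$.
\end{proposition}
\begin{proof}
A \emph{level} is a multiple $\lambda$ of $N$ with $0\leq\lambda\leq\omega+T$. There
are $O(Q^4)$ levels. A \emph{polynomial of level $\lambda$} is an element
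$g\in V_\lambda$ with $\ord g\geq\lambda+G+9N$. A \emph{functional of level $\lambda$}
is a linear functional on $V$ that vanishes on $V_{\lambda-N}$ and has the form
\[
 E(g)=\sum_\gamma\ \sum_{\ba\cdot\bw<\lambda+G}c_{\gamma,\ba}\,g^{[\ba]}(\gamma\one)\, .
\]
Call such a polynomial or functional \emph{short} if its coefficients are integers of
modulus less than $b^N$. Let $F'\subseteq V$ be the span of the short polynomials of
all levels. Let $F''\subseteq V$ be the common kernel of the short functionals of all
levels.

\begin{claim}
\label{claim:short}
Both $F^{G+10N}/(F^{G+10N}\cap F')$ and $F''/(F''\cap F^G)$ have dimension
$O(R/Q^{11})$.
\end{claim}
\begin{proof}
Fix a level. The coefficient vectors of the polynomials of that level form the solution
space of a homogeneous linear system, and so do those of the functionals. Since
$\lambda+G+9N\leq\omega'$, both systems have $O(R)$ equations and $O(R)$ unknowns
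by~\eqref{eq:counts}. Their coefficients are Taylor coefficients of monomials of $V$ at
the points $\gamma\one$, hence integers bounded by $(2L)^A$. Apply
Lemma~\ref{lem:box}(2) with $B=b^N$ and $H=e^{O(h)}$. In either system, the short
solutions span a subspace of codimension $O(Rh/N)=O(R/Q^{15})$. The total loss over all
levels is $O(R/Q^{11})$.

It remains to show that $F^{G+10N}$ is spanned by polynomials that have a level, and
that the annihilator of $F^G$ is spanned by functionals that have a level. Let $g$ be
an element of the adapted basis and put $\lambda:=N\lceil(\deg g)/N\rceil$. If $g$ has
gain at least $G+10N$, then it is a polynomial of level $\lambda$. If $g$ has gain less
than $G$, then $\deg g>\lambda-N$ and $\ord g<\lambda+G$. In that case the
corresponding element of the dual basis vanishes on $V_{\lambda-N}$ and on all elements
of $V$ of order at least $\lambda+G$. It is therefore a functional of level $\lambda$.
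The claim follows from~\eqref{eq:adapted}.
\end{proof}

Choose a basis $g_1,\ldots,g_q$ of $F'$ consisting of short polynomials, of levels
$\lambda_1,\ldots,\lambda_q$. To a vector $\bx=(x_{s,l})\in\CC^{Mq}$ we associate the
sequence $f\in\Rec_2(V)$ given by
\[
 \tilde f_s=\sum_{l=1}^qx_{s,l}\,b^{\lambda_l}g_l\qquad(s\in S_\iota)\, .
\]
This identifies $\CC^{Mq}$ with the space $\mathcal F'$ of those $f\in\Rec_2(V)$ such
that $\tilde f_s\in F'$ for all $s\in S_\iota$. For each multi-index $\ba$ define
$P^{\ba}\in\mathcal V$ by $P^{\ba}_s(z):=f_s^{[\ba]}(z\one)$. It depends linearly on
$\bx$. Translating by $-s\bp$, differentiating, and restricting to the diagonal each
multiply the size of the coefficients by at most $e^{O(h)}$. So
Proposition~\ref{prop:rec}(1) gives
\begin{equation}
 \|P^{\ba}\|\leq e^{O(h)}\,b^{\omega+T+N}\,|\bx|_\infty\, .
\label{eq:Pnorm}
\end{equation}

For each $\ba$ with $\ba\cdot\bw\leq\omega'$, take the coordinates of $P^{\ba}$ along
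an orthonormal basis of $(\mathcal V^\circ)^\perp$, multiply them by $b^{G+7N}$, and
separate real and imaginary parts. We obtain real linear forms in
$\bx\in\mathbb R^{Mq}$. By Proposition~\ref{prop:sample} and~\eqref{eq:counts}, there
are $O(J(\omega')ML/Q^{15})=O(MR/Q^{15})$ of them. By~\eqref{eq:Pnorm}, their
$\ell^1$-norms are at most $e^{O(\omega\log Q)}$. Call $\bx\in\ZZ^{Mq}$ \emph{good} if
$|\bx|_\infty<b^N$ and all these forms have modulus less than~1 at $\bx$. By
Lemma~\ref{lem:box}(1), the good vectors span a subspace
$\mathcal F''\subseteq\mathcal F'$ of codimension $O(MR\log Q/Q^{11})$.

\begin{claim}
\label{claim:size}
If $\bx$ is good, then for all $s\in S_0\cup S_1$, all $\gamma$, and all $\ba$,
\begin{equation}
 |\tilde f_s^{[\ba]}(\gamma\one)|\leq e^{O(h)}\,b^{\ba\cdot\bw-G-7N}\, .
\label{eq:size}
\end{equation}
\end{claim}
\begin{proof}
We have $g_l^{[\ba]}(\gamma\one)=0$ unless $\lambda_l\leq\ba\cdot\bw-G-9N$. Since the
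$x_{s,l}$ and the coefficients of $g_l$ are less than $b^N$ in modulus, this
proves~\eqref{eq:size} for $s\in S_\iota$.

Put $\boldsymbol\eta:=s(\theta\one-\bp)$, so that $|\eta_j|\leq2M\kappa b^{-m_j}$.
Taylor's formula gives
\[
 P^{\ba}_s(\gamma+s\theta)=\tilde f_s^{[\ba]}(\gamma\one+\boldsymbol\eta)
 =\sum_{\ba'}\binom{\ba+\ba'}{\ba}\tilde f_s^{[\ba+\ba']}(\gamma\one)\,
 \boldsymbol\eta^{\ba'}\, .
\]
Only multi-indices of total size at most $A$ contribute, and for these we have
$|\boldsymbol\eta^{\ba'}|\leq e^{O(h)}b^{-\ba'\cdot\bw}$. Hence, for fixed $s$ and
$\gamma$, the bounds~\eqref{eq:size} for all $\ba$ imply the bounds
\begin{equation}
 |P^{\ba}_s(\gamma+s\theta)|\leq e^{O(h)}\,b^{\ba\cdot\bw-G-7N}
\label{eq:size2}
\end{equation}
for all $\ba$. The converse follows by expanding about
$\gamma\one+\boldsymbol\eta$ instead. Thus~\eqref{eq:size2} holds for $s\in S_\iota$,
and it suffices to extend it to all $s$.

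If $\ba\cdot\bw>\omega'$, then $\ba\cdot\bw-G-7N\geq\omega+T+2N$, and~\eqref{eq:size2}
follows from~\eqref{eq:trivial} and~\eqref{eq:Pnorm}. If $\ba\cdot\bw\leq\omega'$, we
apply Proposition~\ref{prop:sample} to $P^{\ba}$. We have just bounded
$\ev_\iota(P^{\ba})$. Since $\bx$ is good,
$\dist(P^{\ba},\mathcal V^\circ)\leq e^{O(h)}b^{-G-7N}$. Finally,
$e^{-Q^5N}\|P^{\ba}\|\leq b^{-G-7N}$ by~\eqref{eq:Pnorm}, because
$\omega'\ll Q^4N\log Q$.
\end{proof}

\begin{claim}
\label{claim:zero}
If $\bx$ is good, then $\tilde f_s\in F''$ for all $s\in S_{1-\iota}$.
\end{claim}
\begin{proof}
Let $\mathcal O:=\ZZ[i][b^{n_1}X_1,\ldots,b^{n_t}X_t]$. This ring is stable under
translation by $\pm\bp$, and it contains every $b^{\lambda_l}g_l$. So
$f_s\in\mathcal O$ for $s\in S_\iota$. By Proposition~\ref{prop:rec}(2), we have
$\delta\tilde f_s\in\mathcal O$ for $s\in S_{1-\iota}$.

Let $E$ be a short functional of level $\lambda$. Then $E(X^{\ba})$ is an integer, and
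it is zero if $\ba\cdot\bn\leq\lambda-N$. The coefficient of $X^{\ba}$ in
$\delta\tilde f_s$ lies in $b^{\ba\cdot\bn}\ZZ[i]$. Hence
$\delta E(\tilde f_s)\in b^{\lambda-N}\ZZ[i]$. On the other hand,
Claim~\ref{claim:size} gives
\[
 |\delta E(\tilde f_s)|\leq e^{O(h)}\,b^N\,b^{(\lambda+G)-G-7N}
 =e^{O(h)}\,b^{\lambda-6N}<b^{\lambda-N}\, .
\]
Therefore $E(\tilde f_s)=0$.
\end{proof}

Starting from $\mathcal F_\iota^{G+10N}$, we now impose three sets of linear conditions
in turn. The condition $f\in\mathcal F'$ costs $O(MR/Q^{11})$ dimensions, by
Claim~\ref{claim:short}. The condition $f\in\mathcal F''$ costs a further
$O(MR\log Q/Q^{11})$. By Claim~\ref{claim:zero}, we then have $\tilde f_s\in F''$ for
all $s\in S_{1-\iota}$. So the condition $f\in\mathcal F_{1-\iota}^G$ costs
$O(MR/Q^{11})$, by Claim~\ref{claim:short} again. The total is at most $MR/Q^{10}$ for
large $N$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
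\mainthm*
\begin{proof}
We keep the assumption $\prod_jm_j/n_j>N^{1-c}$ and the notation introduced since
Section~\ref{sec:param}. Let $\mathcal P:=\Rec_1(V_\omega)$, a subspace of $\Rec_2(V)$,
and put
\[
 w(G):=\dim(\mathcal P\cap\mathcal F_0^G)\, .
\]
The function $w$ is non-increasing. Every element of $V_\omega$ has gain at least
$-\omega$, so $w(-\omega)=\dim\mathcal P$. We estimate $\dim\mathcal P-w(G^*)$ in two
ways.

\begin{claim}
\label{claim:lower}
We have $\dim\mathcal P-w(G^*)\gg MR/Q^7$.
\end{claim}
\begin{proof}
A polynomial of gain at least $G^*$ has order greater than $\omega$ or degree at most
$\omega-G^*$. By~\eqref{eq:adapted}, Lemma~\ref{lem:interp}(1), and~\eqref{eq:counts},
the codimension of $F^{G^*}\cap V_\omega$ in $V_\omega$ is therefore at least
\[
 LJ(\omega)-\dim V_{\omega-G^*}\geq R/(4Q^7)\, .
\]
For $f\in\mathcal P$, the polynomials $\tilde f_s$ with $0\leq s<\#\mathcal U_1$ can be
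chosen freely in $V_\omega$. These indices lie in $S_0$, and $\#\mathcal U_1\gg M$.
\end{proof}

\begin{claim}
\label{claim:step}
For every integer $G$ with $-\omega\leq G<G^*$ we have
$w(G+G_0-20N)\geq w(G)-2MR/Q^{10}$.
\end{claim}
\begin{proof}
Let $\Phi$ be as in Lemma~\ref{lem:interp}(2). Termwise multiplication by $\Phi$ or by
$1-\Phi$ maps $\mathcal P$ into $\Rec_2(V)$. By Proposition~\ref{prop:compare}, the
space
\[
 \mathcal W:=\mathcal P\cap\mathcal F_0^G\cap\mathcal F_1^{G-10N}
\]
has dimension at least $w(G)-MR/Q^{10}$.

Let $f\in\mathcal W$ and $s\in S_0$. By~\eqref{eq:adapted}, $\tilde f_s$ is a linear
combination of polynomials of degree at most $\omega$ and gain at least $G$. The
polynomial $\tilde\Phi_s$ has degree at most $T$ and gain at least $G_0$. Hence
$\Phi f\in\mathcal F_0^{G+G_0}$. The same argument on $S_1$ gives
$(1-\Phi)f\in\mathcal F_1^{G+G_0-10N}$.

Since $G_0\leq T$, we may apply Proposition~\ref{prop:compare} with $\iota=1$ and with
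$G+G_0-20N$ in place of $G$. It shows that the linear map $f\mapsto(1-\Phi)f$ sends a
subspace of $\mathcal W$ of codimension at most $MR/Q^{10}$ into
$\mathcal F_0^{G+G_0-20N}$. Every $f$ in this subspace satisfies
\[
 f=\Phi f+(1-\Phi)f\in\mathcal F_0^{G+G_0-20N}\, .
\]
This proves the claim.
\end{proof}

We have $G_0-20N\geq\tau^2N/2$ and $\omega+G^*\ll\tau^4N\log Q$. Starting at
$G=-\omega$, we therefore reach or pass $G^*$ after $O(Q^2\log Q)$ applications of
Claim~\ref{claim:step}. Hence
\[
 \dim\mathcal P-w(G^*)\ll MR\log Q/Q^8\, .
\]
For large $N$ this contradicts Claim~\ref{claim:lower}.
\end{proof}

\section{Conclusion}
We have proved a power lower bound for the number of digit changes, in every integer
base, of the irrational numbers $(\arg\alpha)/\pi$ and $(\log|\alpha|)/\pi$ with
$\alpha$ algebraic. We have not tried to optimise the exponent. The linear bound
predicted by normality remains open, as does a power bound with exponent independent of
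$\alpha$.

The theorem does not cover $\pi$, $\log2$, or $\log3/\log2$. The proof depends on the
fact that $e^{2\pi iz}$ has period~1. This allows the progression of points $\gamma$ to
be much longer than the order of the recurrence, at no cost in height. For
$\log3/\log2$ the corresponding function is $2^z$, and its values along the progression
are too large for the estimate in Claim~\ref{claim:zero}.

\appendix
\section{Proof of Lemma~\ref{lem:interp}}
\label{sec:interp}
Let $\GG:=\CC^t\times(\CC^\times)^r$, a commutative algebraic group with coordinates
$X_1,\ldots,X_t$, $Y_1,\ldots,Y_r$. Consider the set of $2ML$ distinct points
\[
 \Sigma:=\{(\gamma\one+s\bp,\,\beta_1^s,\ldots,\beta_r^s):0\leq\gamma<L,\ 0\leq s<2M\}\, .
\]
The \emph{local weight} of a function at a point $(x,y)\in\GG$ is the least weight of a
monomial in its Taylor expansion, where $X_j-x_j$ has weight $m_j$ and $Y_l-y_l$ has
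weight $N$. Put $\upsilon:=U/(C_0T)$, so that $\upsilon N=U/(C_0\tau^3)\geq2$.

If $(\gamma,s)\neq(0,0)$ are integers with $|\gamma|<L$ and $|s|<2M$, then
by~\eqref{eq:baker} and~\eqref{eq:normal},
\begin{equation}
 |\gamma+sp_j|\geq N^{-C}-2M\kappa b^{-Q^{21}}>0\qquad(1\leq j\leq t)\, .
\label{eq:distinct}
\end{equation}
So two distinct points of $\Sigma$ differ in every coordinate $X_j$.

\subsection{An Inequality for Curves}
Let $\mathcal C\subseteq\GG$ be an irreducible curve. Below, $P$ ranges over the points
of its smooth projective model, $v_P$ is the order of vanishing at $P$, and $Z$ is the
set of points lying over $\Sigma$. For $P\in Z$ put
\[
 \mu_P:=\min\Bigl(\min_j\frac{v_P(X_j-X_j(P))}{m_j},\
 \min_l\frac{v_P(Y_l-Y_l(P))}N\Bigr)>0\, ,
\]
and define
\[
 \mu:=\sum_{P\in Z}\mu_P,\qquad
 d_X:=\sum_P\max\Bigl(0,\max_j\frac{-v_P(X_j)}{n_j}\Bigr),\qquad
 d_Y:=\sum_P\sum_l|v_P(Y_l)|\, .
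\]

\begin{proposition}
\label{prop:curve}
Every irreducible curve $\mathcal C\subseteq\GG$ satisfies
$\rho\mu\leq d_X+\upsilon d_Y$.
\end{proposition}
\begin{proof}
We may assume that $Z\neq\emptyset$. Let $\mathcal H(x,y)$ be the space of functions on
$\mathcal C$ spanned by the monomials $X^{\ba}Y^{\bu}$ with $\ba\cdot\bn\leq x$ and
$|\bu|_\infty\leq y$. Put $v(f):=\min_{P\in Z}v_P(f)/\mu_P$. A non-zero
$f\in\mathcal H(x,y)$ has at least $\mu v(f)$ zeros and at most $xd_X+yd_Y$ poles, so
\begin{equation}
 \mu\,v(f)\leq xd_X+yd_Y\, .
\label{eq:zeros}
\end{equation}

Suppose first that $\mathcal C$ meets $\Sigma$ in a single point. If some $X_j$ is
non-constant on $\mathcal C$, apply~\eqref{eq:zeros} to $X_j$ minus its value at that
point. This gives $\mu m_j\leq n_jd_X$, and so $\rho\mu\leq d_X$. Otherwise some $Y_l$
is non-constant, and we get $\mu N\leq d_Y$ in the same way. Then
$\rho\mu\leq\upsilon d_Y$. From now on, assume that $\mathcal C$ contains at least two
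points of $\Sigma$.

\emph{Step 1: adding the curve to itself.} The closed subgroup generated by the
differences of points of $\mathcal C$ is connected. It therefore has the form
$H\times\mathbb T$, with $H\subseteq\CC^t$ a linear subspace and $\mathbb T$ a
subtorus. By~\eqref{eq:distinct}, no coordinate $X_j$ vanishes on $H$. If two points of
$\mathcal C\cap\Sigma$ have different indices $s$, then $\mathbb T=(\CC^\times)^r$,
because the $\beta_l$ are multiplicatively independent. In this case put $r':=r$.
Otherwise put $r':=0$, and omit the $Y$-coordinates from the map $\Psi$ below.

Let $g:=\dim H+r'\leq2\tau$, and let $\Psi$ be the map on $\mathcal C^g$ that adds $g$
points in the group. The dimension of the sum of copies of a curve increases by one
with each copy, until the sum is dense in a coset of the subgroup generated by the
differences. So the image of $\Psi$ is dense in a coset $\mathcal K$ of
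$H\times(\CC^\times)^{r'}$. The set $\Sigma':=\Psi((\mathcal C\cap\Sigma)^g)$ has at
most $gL\cdot2gM$ points if $r'=r$, and at most $gL$ points if $r'=0$. In both cases
\begin{equation}
 \#\Sigma'\ll g^2LU^{r'}\, .
\label{eq:sumset}
\end{equation}

\emph{Step 2: two coordinate systems.} Choose a basis $(X_j)_{j\in I}$ of the dual
space of $H$ greedily in increasing order of $j$, and a basis $(X_j)_{j\in I'}$
greedily in decreasing order. We claim that
\begin{equation}
 \prod_{j\in I'}m_j\geq k\prod_{j\in I}n_j\, .
\label{eq:bases}
\end{equation}
The logarithm of the ratio of the two products is $\int_0^\infty\chi(x)\,dx/x$, where
\[
 \chi(x):=\#\{j\in I:n_j\leq x\}-\#\{j\in I':m_j\leq x\}\, .
\]
Let $\rk[j,j']$ be the rank of $X_j,\ldots,X_{j'}$ on $H$. For $n_j\leq x<m_j$ we have
$\chi(x)=\rk[1,j]+\rk[j,t]-\dim H\geq\rk[j,j]=1$. For $m_j\leq x<n_{j+1}$ we have
$\chi(x)=\rk[1,j]+\rk[j+1,t]-\dim H\geq0$. Elsewhere $\chi$ is zero. This
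proves~\eqref{eq:bases}.

\emph{Step 3: an auxiliary function.} Let $\Omega$ be a parameter tending to infinity,
with all other data fixed. Consider the monomials $X^{\ba}Y^{\bu}$ with $\ba$ supported
on $I$, $\ba\cdot\bn\leq\Omega$, $\bu\in\ZZ^{r'}$, and
$|\bu|_\infty\leq\upsilon\Omega/g$. They are linearly independent on $\mathcal K$. We
seek a non-zero linear combination $\Theta$ whose expansion on $\mathcal K$ at each
point of $\Sigma'$, in the coordinates $(X_j)_{j\in I'}$ and $Y_1,\ldots,Y_{r'}$, has
no terms of weight less than $\rho\Omega$. The number of unknowns and the number of
conditions are asymptotic to
\[
 \frac{\Omega^g\,(2\upsilon/g)^{r'}}{(g-r')!\,\prod_{j\in I}n_j}
 \qquad\text{and}\qquad
 \frac{\#\Sigma'\cdot(\rho\Omega)^g}{g!\,N^{r'}\prod_{j\in I'}m_j}\, ,
\]
respectively. By~\eqref{eq:sumset},~\eqref{eq:bases}, and $\rho^g\leq e^2$, the ratio
of the first to the second is
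\[
 \gg\frac k{g^2L}\Bigl(\frac{\upsilon N}{gU}\Bigr)^{r'}\gg Q^7\tau^{-2-4r}\geq Q\, .
\]
As $N$ is large, the ratio exceeds~1. So $\Theta$ exists for some $\Omega>0$.

\emph{Step 4: returning to the curve.} Put $y:=\upsilon\Omega/g$ and
$\mathcal H:=\mathcal H(\Omega,y)$. By Step~1, the function $\Theta\circ\Psi$ is not
zero. It belongs to the sum of the spaces
$\mathcal H(x_1,y)\otimes\cdots\otimes\mathcal H(x_g,y)$ over
$x_1+\cdots+x_g\leq\Omega$. Choose a basis of $\mathcal H$ adapted both to the
filtration by the spaces $\mathcal H(x,y)$ and to the filtration by $v$. Let
$f_1\otimes\cdots\otimes f_g$ be a product of basis elements that occurs in
$\Theta\circ\Psi$ with non-zero coefficient. Then $f_l\in\mathcal H(x_l,y)$ for some
$x_l$ with $\sum_lx_l\leq\Omega$.

We show that $\sum_lv(f_l)\geq\rho\Omega$. At each $P\in Z$ choose a local parameter
and give it weight $1/\mu_P$. At any point of $Z^g$, the non-constant terms of
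$X_j\circ\Psi$ then have weight at least $m_j$, and those of each $Y$-coordinate of
$\Psi$ have weight at least $N$. So all Taylor coefficients of $\Theta\circ\Psi$ of
weight less than $\rho\Omega$ vanish at every point of $Z^g$. The element of the dual
basis corresponding to $f_l$ vanishes on $\{f\in\mathcal H:v(f)>v(f_l)\}$. It is
therefore a linear combination of Taylor coefficients of weight at most $v(f_l)$ at
points of $Z$. Hence the coefficient of $f_1\otimes\cdots\otimes f_g$ is a linear
combination of Taylor coefficients of $\Theta\circ\Psi$ of weight at most
$\sum_lv(f_l)$. As it is not zero, $\sum_lv(f_l)\geq\rho\Omega$.

Summing~\eqref{eq:zeros} over $f_1,\ldots,f_g$ now gives
$\mu\rho\Omega\leq\Omega d_X+\upsilon\Omega d_Y$.
\end{proof}

\subsection{From Curves to Interpolation}
We use two results from algebraic geometry.
\begin{itemize}
\item \emph{Kawamata--Viehweg vanishing}~\cite[Theorem 9.1.18]{Laz04}. If $B$ is a nef
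and big $\QQ$-divisor with simple normal crossing support on a smooth complex
projective variety $\mathcal Y$, then
$H^1(\mathcal Y,\mathcal O(K_{\mathcal Y}+\lceil B\rceil))=0$.
\item \emph{Howald's formula}~\cite{How01}. For rational $\xi>0$, the multiplier ideal
of $(z_1^{q_1},\ldots,z_n^{q_n})$ with exponent $\xi$ is generated by the monomials
$z_1^{a_1}\cdots z_n^{a_n}$ such that $\sum_j(a_j+1)/q_j>\xi$.
\end{itemize}

\begin{proposition}
\label{prop:jets}
Let $W\geq N$ be an integer, and let a polynomial $g_\zeta$ be given for each
$\zeta\in\Sigma$. There is a linear combination $\Phi$ of monomials $X^{\ba}Y^{\bu}$,
with $\ba\cdot\bn\leq W$ and $|\bu|_\infty\leq\upsilon W$, such that $\Phi-g_\zeta$ has
local weight greater than $\rho W-2\tau N$ at $\zeta$, for every $\zeta\in\Sigma$.
\end{proposition}
\begin{proof}
Consider the rational polytope
\[
 \Delta:=\{\ba\in\mathbb R_{\geq0}^t:\ba\cdot\bn\leq1\}\times[-\upsilon,\upsilon]^r\, .
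\]
Its normal fan contains the smooth cone spanned by the first $t$ coordinate vectors.
Take a smooth projective refinement that retains this cone~\cite[Theorem 11.1.9]{CLS}.
The resulting toric variety $\mathcal X$ contains $\GG$ as an open subset. The polytope
defines a nef and big $\QQ$-divisor $D$ supported on $\mathcal X\setminus\GG$. A
multiple of $D$ is globally generated by the monomials at the vertices of the same
multiple of $\Delta$. It follows that $D$ has degree $d_X+\upsilon d_Y$ on the closure
of a curve $\mathcal C\subseteq\GG$.

Put $q:=N!$. Let $\mathfrak a$ be the ideal sheaf that is trivial outside $\Sigma$ and
is generated at $(x,y)\in\Sigma$ by the functions $(X_j-x_j)^{q/m_j}$ and
$(Y_l-y_l)^{q/N}$. Let $\varpi:\mathcal Y\to\mathcal X$ be a log resolution of
$\mathfrak a$ that is an isomorphism outside $\Sigma$. Define the $\QQ$-divisor $E$ by
$\mathfrak a\,\mathcal O_{\mathcal Y}=\mathcal O_{\mathcal Y}(-qE)$.

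The divisor $\varpi^*D-\rho E$ is nef. Indeed, on a curve contracted by $\varpi$, the
divisor $\varpi^*D$ has degree zero and $-E$ has nonnegative degree. A curve lying over
$\mathcal X\setminus\GG$ is disjoint from $E$, and $D$ is nef. Any other curve is the
strict transform of the closure of a curve $\mathcal C\subseteq\GG$. There the degree
is $d_X+\upsilon d_Y-\rho\mu$, which is nonnegative by Proposition~\ref{prop:curve}.

Put $\xi:=\rho W-N>0$. Then
\[
 B:=W\varpi^*D-\xi E=\frac\xi\rho(\varpi^*D-\rho E)+\frac N\rho\varpi^*D
\]
is nef and big. Its support has simple normal crossings, since the supports of
$\varpi^*D$ and $E$ do and are disjoint. The direct image of
$\mathcal O(K_{\mathcal Y}+\lceil B\rceil)$ is
$\mathcal O(K_{\mathcal X}+\lceil WD\rceil)\otimes\mathcal J$, where $\mathcal J$ is
the multiplier ideal of $\mathfrak a$ with exponent $\xi/q$. By Kawamata--Viehweg
vanishing and the Leray spectral sequence, this sheaf has $H^1=0$. Hence the global
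sections of $\mathcal O(K_{\mathcal X}+\lceil WD\rceil)$ realise arbitrary germs modulo
$\mathcal J$ at all points of $\Sigma$ simultaneously.

These sections are the forms
$\Phi\,dX_1\wedge\cdots\wedge dX_t\wedge\frac{dY_1}{Y_1}\wedge\cdots\wedge\frac{dY_r}{Y_r}$,
where $\Phi$ is a linear combination of monomials $X^{\ba}Y^{\bu}$ with
$(\ba+\one,\bu)$ in the interior of $W\Delta$. Such monomials satisfy the stated
bounds. By Howald's formula, every element of $\mathcal J$ has local weight greater than
\[
 \xi-(m_1+\cdots+m_t)-rN\geq\rho W-2\tau N
\]
at each point of $\Sigma$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:interp}]
For Item~1, take $W=\omega$ in Proposition~\ref{prop:jets} and set
$Y_1=\cdots=Y_r=1$. We have $\rho\omega-2\tau N\geq\omega$. So the $LJ(\omega)$ numbers
$f^{[\ba]}(\gamma\one)$ with $\ba\cdot\bw\leq\omega$ can be prescribed arbitrarily for
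$f\in V_\omega$.

For Item~2, take $W=T$, with $g_\zeta=0$ at the points with index $s\in S_0$ and
$g_\zeta=1$ at those with index $s\in S_1$. Define
$\Phi_s(X):=\Phi(X,\beta_1^s,\ldots,\beta_r^s)$. The exponents of $Y$ that occur
satisfy $\|\bu\|\leq C_0\upsilon T=U$, so this sequence lies in $\Rec_1(V_T)$. The
required bounds on the order hold because $\rho T-2\tau N=T+G_0$.
\end{proof}

\end{document}
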